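# The optimal competitive ratio for online allocation with convex costs is a Doob constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buyers arrive online with concave valuations over $m$ goods, and a seller pays a convex cost $f$ on total production. We determine the optimal competitive ratio for every superlinear convex $f$, with no separability, smoothness or monotone-gradient assumption. It equals the best constant in Doob's maximal inequality for the conjugate of $f$, and a deterministic truthful mechanism attains it. For norm costs the same constant governs indivisible combinatorial auctions. We also show that general monotone norms force polynomial ratios in welfare maximization, packing, covering and load balancing, and that the matrix cost $\operatorname{tr}Y^p$ has ratio $\Theta(p^2)$, against $\Theta(p)$ for vectors. Finally, we give an exactly optimal randomized posted-price mechanism for online selection with convex costs at every finite inventory.

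## 1. Introduction

Tan, Yu, Boutaba and Leon-Garcia [1] found the optimal deterministic ratio for selling one good with convex production cost to unit-demand buyers. They asked about multiple resources, multi-unit demand, and optimal randomized algorithms at finite inventory. The first two questions are cases of a problem that goes back to Blum, Gupta, Mansour and Sharma [2]: given the production cost, what is the best competitive ratio?

### Previous results

- **Separable costs.** For $f(y)=\sum_i f_i(y_i)$, Huang and Kim [3] characterized the optimal ratio by a differential equation. For $f_i(y)=y^p$ it is $p^{p/(p-1)}$. Sang, Sun and Tan [4] describe the space of optimal pricing rules, again for separable costs.
- **Non-separable costs.** Azar et al. [5] obtained order-optimal bounds for classes of costs with monotone gradients.
- **Norms.** Kesselheim, Molinaro and Singla [6] obtained polylogarithmic ratios for symmetric norms by supermodular approximation. They conjectured that every monotone norm has such an approximation. They also asked whether online packing into any downward-closed set admits a polylogarithmic ratio.
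- **Martingale methods.** Kesselheim, Molinaro, Patton and Singla [7] showed by minimax that martingale inequalities suffice for competitive fractional covering, load balancing and matching. They raise the problem of extracting concrete algorithms from such arguments.
- **Finite inventory $k$.** Nekouyan Jazi, Sun, Boutaba and Tan [8] proved a lower bound $\alpha^*$ and an upper bound $\alpha^*e^{\alpha^*/k}$, and attained $\alpha^*$ for $k=2$.

To my knowledge, no characterization of the optimal ratio was known for general non-separable costs, even up to a constant factor.

### Model

Let $C\subseteq\mathbb R^m$ be a pointed closed convex cone of bundles. The main case is $C=\mathbb R^m_+$.

A *cost* is a lower semicontinuous convex function $f:C\to[0,\infty]$ with $f(0)=0$ and $f(y)/|y|\to\infty$ as $|y|\to\infty$. Infinite values encode capacities. The conjugate
$$g(z)=\sup_{y\in C}\{\langle z,y\rangle-f(y)\}$$
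is finite on $\mathbb R^m$.

A *valuation* is an upper semicontinuous concave function $v:C\to[-\infty,\infty)$ with $v(0)=0$. Valuations $I=(v_1,\dots,v_T)$ arrive one at a time, with $T$ unknown. Buyer $t$ irrevocably receives $x_t\in C$. The welfare is
$$\sum_t v_t(x_t)-f\Big(\sum_t x_t\Big).$$
Its maximum $\mathrm{OPT}(I)$ is attained, because valuations have affine majorants, $C$ is pointed and $f$ is superlinear. Adding buyers never lowers $\mathrm{OPT}$.

An algorithm is *$(\alpha,\beta)$-competitive* if $\mathrm{OPT}(I)\le\alpha\,\mathbb E\,\mathrm{ALG}(I)+\beta$ for every $I$. The competitive ratio refers to $\beta=0$.

A *tariff mechanism* offers buyer $t$ a convex price function $P_t$ with $P_t(0)=0$, determined by the earlier reports. It gives her a bundle maximizing $v_t-P_t$ and charges $P_t(x_t)$. Such a mechanism is truthful and individually rational.

A *martingale* $M=(M_0,\dots,M_T)$ always takes values in $\mathbb R^m$, lives on a finite probability space and has constant $M_0$. Its length is arbitrary. Write $\ell_z(x)=\langle z,x\rangle$ for the linear valuation with slope $z$, and $\ell_M=(\ell_{M_0},\dots,\ell_{M_T})$.

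### New results

**Theorem 1.** For every cost $f$, every $\alpha\ge1$ and every $\beta\ge0$, the following are equivalent.

(a) Some randomized online algorithm is $(\alpha,\beta)$-competitive.

(b) Every martingale satisfies $\mathbb E\,\mathrm{OPT}(\ell_M)\le\alpha\,\mathbb E\,g(M_T)+\beta$.

(c) Some deterministic tariff mechanism is $(\alpha,\beta)$-competitive, however ties are broken.

So the optimal competitive ratio $D(f)$ is the least $\alpha\ge 1$ satisfying (b) with $\beta=0$, or $\infty$ if there is none. Randomization does not help, and truthfulness costs nothing.

**Corollary 2.** Let $C=\mathbb R^m_+$ and let $f$ be nondecreasing. Let $M^*=\max_tM_t$, taken coordinatewise. Then $D(f)$ is the least $\alpha\ge1$ such that
$$\mathbb E\,g(M^*)\le\alpha\,\mathbb E\,g(M_T)\quad\text{for all nonnegative martingales }M.$$

Throughout, $p>1$ and $q=p/(p-1)$. For $f=\sum_i y_i^p/p$, Corollary 2 is Doob's $L^q$ inequality. Its sharp constant $(q/(q-1))^q=p^{p/(p-1)}$ is the ratio of Huang and Kim.

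A norm is *monotone* if it is a nondecreasing function of the absolute values of the coordinates.

**Theorem 3 (indivisible goods).** Let $f(y)=\|y\|^p/p$ for a monotone norm. Let buyers have arbitrary nonnegative valuations on subsets of $[m]$, with value $0$ for the empty set. For every $\alpha>D(f)$, some truthful-in-expectation mechanism is $(\alpha,\beta)$-competitive with $\beta=\beta(f,\alpha)<\infty$. For $\alpha<D(f)$, no algorithm is $(\alpha,\beta)$-competitive for any finite $\beta$.

**Theorem 4 (general norms).** Let $\gamma=\log_4(3/2)>0.292$. For each $m=4^d$ there is a monotone norm on $\mathbb R^m$ with the following properties.

1. $D(\|\cdot\|^p/p)\ge m^{\gamma q}$.
2. Every randomized algorithm for fractional online load balancing or fractional online set cover under this norm has ratio at least $m^\gamma$.
3. The same bound holds for fractional online packing into its unit ball, with at most $m$ items and values in $[m^{-1/2},1]$.
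4. If the norm is approximated within a factor $a$ by a norm whose $r$-th power is supermodular, then $ar\ge m^\gamma\ln2$.

On the other hand, $D(\|\cdot\|^2/2)\le4m$ for every monotone norm.

Parts 3 and 4 answer the question and refute the conjecture of [6].

**Theorem 5 (matrix costs).** Let $C$ be the cone of positive semidefinite $n\times n$ matrices, and let $f(Y)=\operatorname{tr}(Y^p)/p$. As $p\to\infty$, we have $D(f)=O(p^2)$ uniformly in $n$, and $D(f)=\Omega(p^2)$ when $n\ge e^p$.

**Theorem 6 (finite inventory).** In the model of [1], for every inventory $k$ and every convex cost, a posted-price mechanism using one uniform random number is optimal among all randomized online algorithms. It attains the lower bound of [8].

Section 6 gives the ratio and the prices.

**Credit and scope.** Turning a martingale inequality into a deterministic strategy through its extremal function is Burkholder's method; see [9, 10]. The main new step here is Lemma 7, which shows that the extremal function can itself serve as a tariff. That tariff is explicit, but I do not claim it is computable in polynomial time. The worst-case ratio for squared norms, between $m^{0.584}$ and $4m$, remains open.

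## 2. Proof of Theorem 1

Clearly (c) implies (a).

### (a) implies (b)

Present the random instance $\ell_M$, and fix the algorithm's internal randomness. Then $x_t$ is a function of $M_0,\dots,M_t$, so $\mathbb E\langle M_t,x_t\rangle=\mathbb E\langle M_T,x_t\rangle$. With $y=\sum_tx_t$,
$$\mathbb E\,\mathrm{ALG}=\mathbb E[\langle M_T,y\rangle-f(y)]\le\mathbb E\,g(M_T).\tag{1}$$
Averaging over the internal randomness and applying (a) gives (b).

### (b) implies (c)

For a list $I$ of valuations and $y\in C$, define
$$J(M;I,y)=\mathbb E\big[\mathrm{OPT}(I,\ell_M)-\alpha g(M_T)\big]+\alpha\langle M_0,y\rangle,\qquad V(I,y)=\sup_MJ(M;I,y).$$
As a supremum of affine functions, $V(I,\cdot)$ is convex and lower semicontinuous. Condition (b) says that $V(\varnothing,0)\le\beta$. Constant martingales and Fenchel duality give
$$V(I,y)\ge\mathrm{OPT}(I)+\alpha\sup_z\{\langle z,y\rangle-g(z)\}=\mathrm{OPT}(I)+\alpha f(y).\tag{2}$$

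Take martingales $M^1,\dots,M^r$, padded to equal length by repeating their last values, and a probability vector $\lambda$. Their *mixture* $M$ starts at $z=\sum_j\lambda_jM^j_0$, draws $j$ with probability $\lambda_j$, and then follows $M^j$. It is a martingale, and for all $y$,
$$J(M;I,y)\ \ge\ \sum_j\lambda_jJ\big(M^j;(I,\ell_z),y\big)\ \ge\ \sum_j\lambda_jJ(M^j;I,y).\tag{3}$$
The second inequality holds term by term.

**The mechanism.** After reports $I$ and total allocation $y$, offer the tariff
$$P(x)=\frac{V(I,y+x)-V(I,y)}{\alpha}.$$

**Lemma 7.** Suppose $V(I,y)<\infty$, and let $v$ be a valuation. Then $v-P$ attains its maximum $u\ge0$ on $C$. Every maximizer $x$ satisfies
$$V\big((I,v),y+x\big)\le V(I,y+x)+u<\infty.$$

*Proof.* The function $v-P$ is upper semicontinuous and vanishes at $0$. By (2) it tends to $-\infty$ at infinity. Hence a maximizer $x$ exists, $u\ge0$, and $P(x)$ is finite. Put $y'=y+x$.

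**Step 1: a nearly supporting martingale.** For each martingale $M$, define an upper semicontinuous concave function on $C$ by
$$h_M(\xi)=v(\xi)-\frac{J(M;I,y+\xi)-V(I,y)}{\alpha}.$$
Then $\inf_Mh_M=v-P\le u$. Fix $\delta>0$. We claim that a single $M$ satisfies $h_M\le u+\delta$ on all of $C$.

The closed sets $\{h_M\ge u+\delta\}$ have empty intersection. For large $R$, the sets belonging to the $2m$ constant martingales $\pm Re_i$ have bounded intersection, since $v$ has an affine majorant. By compactness, there are $M^1,\dots,M^r$ with $\min_jh_{M^j}<u+\delta$ everywhere. Thus the nonempty convex set
$$\{s\in\mathbb R^r:\ \text{some }\xi\in C\text{ has }s_j\le h_{M^j}(\xi)\text{ for all }j\}$$
is disjoint from $[u+\delta,\infty)^r$. A separating hyperplane gives a probability vector $\lambda$ with $\sum_j\lambda_jh_{M^j}\le u+\delta$. By (3), the corresponding mixture $M$ proves the claim.

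Let $z=M_0$. Since $J(M;I,y+\xi)\le V(I,y)+\alpha\langle z,\xi\rangle$, the claim gives
$$v(\xi)-\langle z,\xi\rangle\le u+\delta\qquad\text{for all }\xi\in C.\tag{4}$$
At $\xi=x$, where $u=v(x)-P(x)$, it gives
$$J(M;I,y')\ge V(I,y')-\alpha\delta.\tag{5}$$

**Step 2: perturbation.** Fix any martingale $N$. Let the random vector $\xi$ be the bundle that $v$ receives in an optimal allocation for $(I,v,\ell_N)$. The number
$$\kappa=\mathbb E[v(\xi)-\langle N_0,\xi\rangle]$$
is finite and does not depend on $\delta$.

For $0<\varepsilon<1$, put $z_\varepsilon=(1-\varepsilon)z+\varepsilon N_0$. Replace the buyer $v$ by $\ell_{z_\varepsilon}$ and keep the allocation. The welfare falls by $v(\xi)-\langle z_\varepsilon,\xi\rangle$, so (4) yields
$$J\big(N;(I,\ell_{z_\varepsilon}),y'\big)\ge J\big(N;(I,v),y'\big)-(1-\varepsilon)(u+\delta)-\varepsilon\kappa .$$
The mixture of $M$ and $N$ with weights $1-\varepsilon$ and $\varepsilon$ starts at $z_\varepsilon$. By (3) and (5),
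$$V(I,y')\ge(1-\varepsilon)\big(V(I,y')-\alpha\delta\big)+\varepsilon\Big[J\big(N;(I,v),y'\big)-(1-\varepsilon)(u+\delta)-\varepsilon\kappa\Big].$$
This inequality no longer involves $M$. Let $\delta\to0$, subtract $(1-\varepsilon)V(I,y')$, divide by $\varepsilon$, and let $\varepsilon\to0$. We get
$$V(I,y')\ge J\big(N;(I,v),y'\big)-u.$$
Taking the supremum over $N$ proves the lemma. ∎

Now let $V_t=V((v_1,\dots,v_t),\,x_1+\dots+x_t)$, and let $u_t\ge0$ be the utility of buyer $t$. We have $V_0\le\beta$. By induction and Lemma 7, the mechanism is well defined and
$$V_t\le V_{t-1}+\alpha P_t(x_t)+u_t\le V_{t-1}+\alpha v_t(x_t).$$
Summing and using (2),
$$\mathrm{OPT}(I)+\alpha f\Big(\sum_tx_t\Big)\le V_T\le\beta+\alpha\sum_tv_t(x_t).$$
This is (c), and Theorem 1 is proved. ∎

**Proof of Corollary 2.** An optimal allocation for $\ell_M$ gives each good to the buyer who values it most. Hence $\mathrm{OPT}(\ell_M)=g(M^*)$. The function $g$ is nondecreasing, and $g(z)=g(z^+)$ because $f$ is nondecreasing. Replacing $M_t$ by $\mathbb E[M_T^+\mid\mathcal F_t]\ge M_t$ therefore preserves $g(M_T)$ and does not lower $g(M^*)$. So nonnegative martingales suffice in (b). ∎

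**Remark (bounded values).** Let $C=\mathbb R^m_+$, and suppose marginal values are known to be at most a vector $U$. That is, $v(x)\le v(x')+\langle U,x-x'\rangle$ whenever $0\le x'\le x$. Then Theorem 1 holds for this class with $\ell_z(x)=\langle z\wedge U,x\rangle$. The proof changes in three places.

- The equality in (1) becomes "$\le$".
- Apply (4) to $\xi$ with the coordinates where $z_i>U_i$ set to zero. This gives $v(\xi)-\ell_z(\xi)\le u+\delta$.
- Step 2 uses $\kappa=\mathbb E[v(\xi)-\ell_{N_0}(\xi)]$ and the concavity of $z\mapsto\ell_z(\xi)$.

## 3. Indivisible goods: proof of Theorem 3

For $z\ge0$ we have $g(z)=\|z\|_*^q/q$, where $\|\cdot\|_*$ is the dual norm. Scaling $f$ by a constant scales $g$ by a constant, so $D(af)=D(f)$ for all $a>0$.

**Upper bound.** For $x\in[0,1]^m$, let $v_t(x)$ be buyer $t$'s largest expected value from a lottery over sets with marginals $x$. Put $v_t=-\infty$ elsewhere. This is a valuation.

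Fix $a>1$ and run the mechanism of Theorem 1 for the cost $af$. Give buyer $t$ an independent sample from her best lottery with marginals $x_t$, and charge $P_t(x_t)$. This is truthful in expectation.

Let $Y$ be the realized production and $y=\mathbb EY=\sum_tx_t$. Each $Y_i$ is a sum of independent Bernoulli variables. So $\mathbb E|Y_i-y_i|^p=O_p(1+y_i^{p/2})$, by Jensen's inequality for $p\le2$ and Rosenthal's inequality for $p>2$. By Minkowski's inequality,
$$(\mathbb E\|Y\|^p)^{1/p}\le\|y\|+O_f(1+\|y\|^{1/2}).$$
Hence $\mathbb Ef(Y)\le af(y)+b$ for a constant $b=b(f,a)$.

Let $s=a^{-1/(p-1)}<1$, and scale the optimal integral allocation by $s$. By concavity it keeps at least an $s$ fraction of its value. Also $af(sy^*)=sf(y^*)$ for every $y^*$. So the fractional optimum for the cost $af$ is at least $s\,\mathrm{OPT}$. Therefore
$$\mathbb E\,\mathrm{ALG}\ge s\,\mathrm{OPT}/D(f)-b.$$
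Choose $a$ so close to $1$ that $D(f)/s\le\alpha$.

**Lower bound.** Fix a nonnegative martingale $M$ and $\lambda>0$. At stage $t$, for each good $i$, present sufficiently many buyers who want one copy of $i$ at value $\lambda M_{t,i}$. As in (1), $\mathbb E\,\mathrm{ALG}\le\lambda^q\,\mathbb Eg(M_T)$. Rounding down the optimal fractional production gives
$$\mathrm{OPT}\ge\lambda^qg(M^*)-\lambda\|M^*\|_1.$$
Let $\lambda\to\infty$. Any $(\alpha,\beta)$ guarantee then implies $\mathbb Eg(M^*)\le\alpha\,\mathbb Eg(M_T)$, so $\alpha\ge D(f)$. ∎

## 4. General norms: proof of Theorem 4

We nest $\ell_1$ and $\ell_\infty$ alternately. The idea that such nesting makes martingale constants grow exponentially in the depth comes from Banach space theory; see Qiu [11].

Let $\|x\|_{(0)}=|x|$ on $\mathbb R$. For a vector made of four blocks $x^{11},x^{12},x^{21},x^{22}\in\mathbb R^{4^d}$, put
$$\|x\|_{(d+1)}=\max_{j=1,2}\big(\|x^{j1}\|_{(d)}+\|x^{j2}\|_{(d)}\big).$$
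The dual norm obeys the same recursion with the maximum and the sum exchanged.

**Lemma 8.** Let $m=4^d$ and $T=2^d$. On some finite filtered probability space there are adapted, pairwise disjoint sets $S_1,\dots,S_T\subseteq[m]$, an $\mathcal F_T$-measurable vector $W\ge0$, and constants $w_t\in[2^{-d},1]$ such that:

(i) $\|W\|_{(d),*}\le1$;

(ii) $\mathbb E[W_i\mid\mathcal F_t]=w_t$ for all $i\in S_t$, and $\sum_tw_t=(3/2)^d=m^\gamma$;

(iii) in every outcome there are $i_t\in S_t$ with $\|\sum_te_{i_t}\|_{(d)}\le1$.

*Proof.* For $d=0$, take $S_1=\{1\}$ and $W=w_1=1$.

To pass from $d$ to $d+1$, take independent copies $(S',W')$ and $(S'',W'')$ of the construction, and an independent uniform $b\in\{1,2\}$.

- In the first $T$ steps, reveal the first copy. The set at step $t$ consists of the copies of $S'_t$ in both blocks $(1,1)$ and $(2,1)$.
- In the next $T$ steps, reveal $b$ and then the second copy. The set at step $T+t$ is the copy of $S''_t$ in block $(b,2)$.

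Let $W$ equal $W'$ on block $(b,1)$, equal $W''$ on block $(b,2)$, and vanish elsewhere. Then (i) holds.

The new constants are $w_t/2$ in the first half and $w_t$ in the second half. This gives (ii).

For (iii), make the first-half choices in block $(3-b,1)$ and the second-half choices in block $(b,2)$. Each of the two terms in the maximum is then at most $1$. ∎

Use the norm $\|\cdot\|_{(d)}$, and put $M_t=\mathbb E[W\mid\mathcal F_t]$ with $M_0=\mathbb EW$. For any adapted vectors $x_t\ge0$ supported on $S_t$, properties (i) and (ii) give
$$\mathbb E\sum_tw_t\|x_t\|_1=\mathbb E\Big\langle W,\sum_tx_t\Big\rangle\le\mathbb E\Big\|\sum_tx_t\Big\|.\tag{6}$$
This also holds for randomized algorithms, by conditioning on their randomness.

**Part 1.** We have $\|M_T\|_*\le1$, while $\|M^*\|_*\ge\langle M^*,\sum_te_{i_t}\rangle\ge m^\gamma$. Apply Corollary 2.

**Part 2.** Let job $t$ have unit size and be assignable to the machines in $S_t$. The optimum is at most $1$ by (iii). An online assignment has $\|x_t\|_1=1$, so its expected cost is at least $m^\gamma$ by (6).

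For set cover, let element $t$ belong to the sets indexed by $S_t$. Let $x_t$ be the algorithm's solution at time $t$, restricted to $S_t$. Then $\|x_t\|_1\ge1$. Since the $S_t$ are disjoint, the final solution dominates $\sum_tx_t$, and (6) applies again.

**Part 3.** At stage $t$, for each $i\in S_t$, present an item with size vector $e_i$ and value $w_t$. The optimum is at least $m^\gamma$ by (iii). The expected online value is at most $1$ by (6).

**Part 4.** If the $r$-th power of a monotone norm is supermodular, greedy load balancing under it has ratio at most $1/(2^{1/r}-1)\le r/\ln2$ [6, §1.1]. Running greedy on the approximating norm therefore has ratio at most $ar/\ln 2$ for our norm. Now apply Part 2.

**The upper bound.** By sign symmetry, the John ellipsoid of the dual unit ball is axis-parallel. So some weighted Euclidean norm satisfies $|z|_E\le\|z\|_*\le\sqrt m\,|z|_E$. Doob's $L^2$ inequality in each coordinate gives
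$$\mathbb E\|M^*\|_*^2\le m\,\mathbb E|M^*|_E^2\le4m\,\mathbb E|M_T|_E^2\le4m\,\mathbb E\|M_T\|_*^2.$$
Corollary 2 completes the proof. ∎

## 5. Matrix costs: proof of Theorem 5

With the trace inner product on symmetric matrices, $g(Z)=\operatorname{tr}(Z_+^q)/q$, where $Z_+$ is the positive part.

**Upper bound.** We use Junge's noncommutative Doob inequality [12], applied to matrix-valued random variables. For every positive semidefinite random matrix $A$ and every filtration, there is a random matrix $B$ such that
$$B\succeq\mathbb E[A\mid\mathcal F_t]\ \text{ for all }t,\qquad\mathbb E\operatorname{tr}B^q\le\delta_q^{\,q}\,\mathbb E\operatorname{tr}A^q.$$
Here $\delta_q$ depends only on $q$, and $\delta_q=O((q-1)^{-2})$ as $q\to1$ [13, Theorems 4 and 6].

Take $A=(M_T)_+$. Then $B\succeq M_t$ for all $t$, so $\mathrm{OPT}(\ell_M)\le g(B)$. Theorem 1 gives $D(f)\le\delta_q^{\,q}$. This is $O(p^2)$, because $(q-1)^{-1}<p$ and $p^{q-1}\to1$.

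**Lower bound.** We adapt the Hilbert-matrix example of [13]. By padding with zeros, we may assume $n=\lceil e^p\rceil$. Let $\sigma$ be uniform on $\{\pm1\}^n$, and let $\sigma_{\le t}$ be $\sigma$ with the coordinates after $t$ set to zero. Define
$$M_t=\mathbb E[\sigma\sigma^\top\mid\sigma_1,\dots,\sigma_t]\succeq\sigma_{\le t}\sigma_{\le t}^\top .$$
Then $g(M_n)=n^q/q$.

For $1\le t\le n$, put $X_t=a_ta_t^\top$, where $a_t(j)=\sigma_j/(t-j+\frac12)$. The numbers $1/(l+\frac12)$, $l\in\mathbb Z$, are the Fourier coefficients of $i\pi e^{-i\theta/2}$ on $(0,2\pi)$. So the Toeplitz matrix with entries $1/(t-j+\frac12)$ has operator norm at most $\pi$. Hence $\sum_tX_t\preceq\pi^2\,\mathrm{Id}$. Moreover,
$$\sum_t\langle M_t,X_t\rangle\ge\sum_{t=1}^n\Big(\sum_{l=0}^{t-1}\frac1{l+1/2}\Big)^2\ge\sum_{t=1}^n\ln^2(2t+1)\ge\frac n2\ln^2n.$$
Allocate $\lambda X_t$ to buyer $t$ and optimize over $\lambda\ge0$:
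$$\mathrm{OPT}(\ell_M)\ge\max_{\lambda\ge0}\Big\{\frac{\lambda n\ln^2n}{2}-\frac{n(\lambda\pi^2)^p}{p}\Big\}=\frac1q\Big(\frac{n\ln^2n}{2\pi^2n^{1/p}}\Big)^q.$$
Since $\ln n\ge p$ and $n^{1/p}<4$, Theorem 1 gives $D(f)\ge(p^2/(8\pi^2))^q=\Omega(p^2)$. ∎

## 6. Finite inventory: proof of Theorem 6

In the model of [1], the seller can produce $k$ indivisible units at marginal costs $c_1\le\dots\le c_k$. Each buyer wants one unit and has a value $v_t\in[L,U]$, where $L>c_1$. Let $F$ be the piecewise-linear interpolation of the total cost on $[0,k]$, and let $g(v)=\sum_j(v-c_j)^+$.

Call $\alpha\ge1$ *feasible* if some nondecreasing right-continuous function $\psi:[L,U]\to[0,k]$ satisfies
$$v\psi(v)-\int_L^v\psi(\eta)\,d\eta-F(\psi(v))\ge\frac{g(v)}\alpha\qquad\text{for all }v\in[L,U].\tag{7}$$
We show that the optimal randomized ratio is the least feasible $\alpha$.

**Necessity.** This direction follows [1, 8]. Let $\alpha$ be the infimum of the achievable ratios, and take an $(\alpha+1/n)$-competitive algorithm. Present $k$ buyers at each point of the $n$-th dyadic grid of $[L,U]$, in increasing order. Let $\psi_n(v)$ be the expected number of sales to buyers of value at most $v$.

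If the input stops at a grid point $v$, the optimum is $g(v)$. The expected value collected is $v\psi_n(v)-\int_L^v\psi_n$, and the expected cost is at least $F(\psi_n(v))$ by Jensen's inequality. By Helly's theorem, a subsequence of $(\psi_n)$ converges pointwise. The limit satisfies (7) at every dyadic point, including $U$. Its right-continuous version satisfies (7) everywhere.

**The mechanism.** Given $\psi$ satisfying (7), let $\varphi(s)=\min\{v\in[L,U]:\psi(v)\ge s\}$, with $\min\varnothing=\infty$.

> Draw $\theta$ uniformly from $(0,1]$, once. After $j$ sales, post the price $\varphi(j+\theta)$. A buyer purchases if her value is at least the price.

The shared offset is systematic sampling. As I recall, the authors of [8] have also used it for pricing without production costs.

**The rounding loses nothing.** Define a fractional process by
$$y_0=0,\qquad y_t=\min\{y_{t-1}+1,\ \max\{y_{t-1},\psi(v_t)\}\}.$$
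Put $x_t=y_t-y_{t-1}$ and $y=y_T$. For $s\ge0$, let $R(s)$ count the integers $j\ge0$ with $j+\theta\le s$.

After $j$ sales, buyer $t$ purchases exactly when $j+1\le R(\psi(v_t))$. The map $R$ commutes with minimum, maximum and adding $1$. By induction, exactly $R(y_t)$ units are sold to the first $t$ buyers.

We have $\mathbb ER(s)=s$ and $R(s)\in\{\lfloor s\rfloor,\lceil s\rceil\}$, so $\mathbb EF(R(s))=F(s)$. Therefore
$$\mathbb E\,\mathrm{ALG}=\sum_tv_tx_t-F(y)=\sum_tu_t+H(y),$$
where
$$u_t=\int_{y_{t-1}}^{y_t}(v_t-\varphi(s))\,ds\ge0,\qquad H(s)=\int_0^s\varphi-F(s).$$
By Fubini's theorem, (7) says that $H(\psi(v))\ge g(v)/\alpha$.

**Competitiveness.** Let $\lambda=\inf\{v:\psi(v)>y\}$, with $\lambda=U$ if this set is empty. Then $\varphi\le\lambda$ on $[0,y]$. A buyer with $v_t>\lambda$ has $\psi(v_t)>y_t$, so $x_t=1$ and $u_t\ge v_t-\lambda$. Hence
$$\mathrm{OPT}\le\sum_t(v_t-\lambda)^++g(\lambda)\le\sum_tu_t+g(\lambda).$$
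So the mechanism is $\alpha$-competitive on this input whenever $H(y)\ge g(\lambda)/\alpha$. There are three cases.

- Suppose $\lambda>L$. Then $y\in[\psi(\lambda-),\psi(\lambda)]$. On the interior of this interval $\varphi=\lambda$, so $H$ is concave on it. By (7) and continuity, $H\ge g(\lambda)/\alpha$ at both endpoints, and hence at $y$.
- Suppose $\lambda=L$ and $H(y)\ge H(\psi(L))$. Then (7) at $v=L$ gives the required bound.
- Suppose $\lambda=L$ and $H(y)<H(\psi(L))$. Then $y<\psi(L)$, so every buyer is served. On $[0,\psi(L)]$, the function $H(s)=Ls-F(s)$ is concave, so its right slope at $y$ is positive. Every unit produced thus costs less than $L$, and serving every buyer is optimal.

So every feasible $\alpha$ is attained by posted prices.

Finally, the lower bound of [8] is the infimum of those $\alpha$ for which (7) has a solution of the form $\psi=\sum_j\psi_j$, with $0\le\psi_j\le1$ and with $\sum_jc_j\psi_j$ in place of $F(\psi)$. Since $\sum_jc_j\psi_j\ge F(\psi)$, each such $\alpha$ is feasible. Their lower bound is therefore exactly the optimal ratio. ∎
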